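\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\para}[1]{\par\vspace{6pt}{\bf (#1)}}

\begin{document}

\title{Fujita's bound at non-Cartier points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an ample line bundle on a projective variety $Y$ of dimension $n$
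with arbitrary singularities, and let $f:X\to Y$ be a surjection from a smooth
projective variety with $f_*\omega_X\neq0$. We prove that at \emph{every} point
of $Y$ some global section of $f_*\omega_X\otimes L^{n+1}$ is a minimal local
generator. This follows from a sharp numerical criterion, which also applies to
adjoint Weil divisors on klt pairs at the points where they are not Cartier.

Applied to symmetric products, the criterion produces jets. For instance, if
$K_Y+\Delta+tL$ is Cartier on a klt pair of dimension $n\ge2$ and $t>2n$, then
the morphism it defines has nonzero differential at every point.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\subsection*{Contents}
\begin{enumerate}
  \item[0.] Introduction
  \item[1.] A local invariant of adjoint sheaves
  \item[2.] A theorem of Fujita type without the Cartier hypothesis
\end{enumerate}

\subsection*{Notations}
\begin{tabbing}
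99\=999999999999\=9999999999999999999999999999\kill
  \>$\lceil\cdot\rceil,\ \lfloor\cdot\rfloor,\ \{\cdot\}$
      \> round-up, round-down, fractional part\\
  \>$\equiv$ \> numerical equivalence\\
  \>$\m_y$ \> maximal ideal of the point $y$\\
  \>$A_{X,B}(v)$ \> log discrepancy of the valuation $v$\\
  \>$|\alpha|$ \> sum of the coordinates of the vector $\alpha$
\end{tabbing}

\section{Introduction}

Varieties are reduced, irreducible and defined over $\C$. Let $Y$ be a
projective variety of dimension $n\ge1$ and $y$ a closed point of $Y$. Freeness
criteria on singular varieties, such as those of \cite{ELM} for terminal
threefolds and \cite{M} for normal surfaces, assume that the adjoint divisor is
Cartier at $y$. They therefore say nothing about $K_Y+mL$ at a non-Gorenstein
point, or about a direct image of a canonical bundle at a critical value. Both
are examples of the following notion.

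\begin{definition}
Let $N$ be a $\Q$-Cartier $\Q$-divisor on $Y$. An \emph{adjoint sheaf for $N$}
is a nonzero sheaf $\G=f_*\Ocal_X(P)$, where $f:X\to Y$ is a surjective morphism
from a smooth projective variety, $(X,B)$ is a klt pair, and $P$ is an integral
divisor with $P\equiv K_X+B+f^*N$.
\end{definition}

Suppose that $N$ is nef and big and that $N^d\cdot Z>n^d$ for every subvariety
$Z\ni y$ of dimension $d\geq1$. Our main result (Theorem \ref{thm:main}) says
that the evaluation map
\[
  H^0(Y,\G)\longrightarrow \G_y/\m_y\G_y
\]
is then nonzero. Nothing is assumed about the singularities of $Y$, $f$ or $\G$
at $y$. The bound is sharp, and in this generality no numerical hypothesis
makes the map surjective.

In \S1 we attach an invariant $\sigma_\rho(y)$ to $\G$ and show that, in a
suitable range, it is computed only by valuations lying over $y$. The strategy
comes from OpenAI's recent proof of Fujita's freeness conjecture for smooth
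varieties \cite{O}. In \S2 we prove the main theorem and apply it to Weil
divisors and to jets. The result on jets falls short of Fujita's very ampleness
conjecture, since it separates one tangent direction at each point and not all
of them. However, it holds at every klt point, with a bound linear in $n$.

\section{A local invariant of adjoint sheaves}

In this section $f$, $B$, $P$ and $\G$ are fixed, as in the definition above.

\para{1.1}
By a \emph{valuation} we mean a positive rational multiple $v$ of $\ord_E$,
where $E$ is a prime divisor on a smooth projective birational model of $X$. We
write $Z(v)$ for the image of $E$ in $Y$. Let $\ff\subset\Ocal_X$ be the ideal
such that $f^*\G\to\Ocal_X(P)$ has image $\ff\cdot\Ocal_X(P)$.

\begin{definition}
The \emph{discrepancy of $\G$ along $v$} is $a(v)=A_{X,B}(v)+v(\ff)>0$. For a
nonzero ideal $\fa\subset\Ocal_Y$ and a point $z\in Y$, put
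\[
  \gamma_z(\fa)=\max\{\,v(\fa)/a(v) \mid z\in Z(v)\,\}.
\]
\end{definition}

Let $\mu:X'\to X$ be a log resolution of $B$, $\ff$ and $\fa\Ocal_X$. Write
$K_{X'}+B'=\mu^*(K_X+B)$, $\ff\Ocal_{X'}=\Ocal(-F)$ and
$\fa\Ocal_{X'}=\Ocal(-G)$. Then $a(v)$ is the log discrepancy of $(X',B'-F)$,
so the maximum exists and is attained by a prime divisor on $X'$. In particular
$\gamma_z(\fa)$ is rational, and it is upper semicontinuous in $z$.

For rational $c>0$, the multiplier ideal of $(X,B;\fa^c)$ gives a subsheaf
\[
  \G(\fa^c)=(f\mu)_*\Ocal_{X'}\bigl(\mu^*P-\lfloor B'+cG\rfloor\bigr)\subset\G .
\]
A germ $g\in\G_z$ lies in $\G(\fa^c)_z$ if and only if
\begin{equation}\label{eq:member}
  v(g)+A_{X,B}(v)>c\,v(\fa)\qquad\text{for all $v$ with $z\in Z(v)$.}
\end{equation}
For such $v$, the least value of $v(g)$ on $\G_z$ is $v(\ff)$. Hence
\begin{equation}\label{eq:jump}
  \G(\fa^c)_z=\G_z\iff c\,\gamma_z(\fa)<1 .
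\end{equation}

\para{1.2}
We use Koll\'ar's theorem in the following form.

\vspace{4pt}
{\bf Theorem. (\cite[Theorem 10.19]{Ko1})}
{\em Let $g:V\to W$ be a surjective morphism of projective varieties, with $V$
smooth. Let $Q$ be an integral divisor with $Q\equiv K_V+\Lambda+g^*D$, where
$(V,\Lambda)$ is klt and $D$ is $\Q$-Cartier. Then the sheaves
$R^jg_*\Ocal_V(Q)$ are torsion-free. If $D$ is nef and big, they have no higher
cohomology.}
\vspace{4pt}

If $W$ is not normal, one factors $g$ through the normalization. A semiample
$\Q$-divisor may be added to $\Lambda$, since it can be represented by a small
multiple of a general smooth divisor.

\para{1.3}
The divisor $B'-F$ is not effective, and thresholds of non-effective pairs need
not be semicontinuous in families. Here they are, because $F$ is the relative
fixed part of an adjoint divisor.

\begin{Lemma}\label{lem:usc}
Let $T$ be a variety and $\fa\subset\Ocal_{Y\times T}$ an ideal whose
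restrictions $\fa_t\subset\Ocal_Y$ are all nonzero. Then the function
$(z,t)\mapsto\gamma_z(\fa_t)$ takes finitely many values and is upper
semicontinuous.
\end{Lemma}

\begin{proof}
When $T$ is smooth, we apply (1.1) also to $X\times T\to Y\times T$, with the
pull-backs of $B$ and $P$. The resulting sheaf $\G_T$ is the pull-back of $\G$.
By generic smoothness, a log resolution on $X\times T$ restricts to a log
resolution, with the same coefficients, on all fibres over a dense open subset
of $T$. Over this subset
\begin{equation}\label{eq:generic}
  \gamma_z(\fa_t)=\gamma_{(z,t)}(\fa)\qquad\text{for all }z\in Y.
\end{equation}
By noetherian induction our function is constructible and takes finitely many
values. Semicontinuity can therefore be tested on curves. So let $T$ be a
smooth projective curve, and let $0\in T$ be a point with $\fa_0\ne0$. The
right side of \eqref{eq:generic} is upper semicontinuous on $Y\times T$, so it
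suffices to prove that $\gamma_{(z,0)}(\fa)\le\gamma_z(\fa_0)$.

Take a rational $c>0$ with $c\,\gamma_z(\fa_0)<1$. Put $X_0=X\times\{0\}$. Let
$\mu:V\to X\times T$ be a log resolution of $B\times T+X_0$ and $\fa$, with
$\fa\Ocal_V=\Ocal(-G)$. Let $V_0$ be the strict transform of $X_0$, and
$g:V\to Y\times T$ the induced map. Define $\Theta$ and $Q$ by
\[
  K_V+V_0+\Theta=\mu^*(K_{X\times T}+B\times T+X_0)+cG,\qquad
  Q=\mu^*(P\times T)-\lfloor\Theta\rfloor .
\]
Since $\fa_0\neq0$, $V_0$ is not a component of $\Theta$. By adjunction,
$g_*\Ocal_{V_0}(Q)=\G(\fa_0^c)$. Since $\mu^*X_0\ge V_0$, we have
$g_*\Ocal_V(Q)\subset\G_T(\fa^c)$.

Modulo pull-backs from $Y\times T$, we have $Q-V_0\equiv K_V+\{\Theta\}-cG$,
and $-G$ is base point free. By (1.2), $R^1g_*\Ocal_V(Q-V_0)$ is torsion-free.
The connecting map from the torsion sheaf $g_*\Ocal_{V_0}(Q)$ is then zero, so
$g_*\Ocal_V(Q)\to\G(\fa_0^c)$ is onto. By \eqref{eq:jump}, $\G_T(\fa^c)$ maps
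onto $\G_T|_{Y\times\{0\}}=\G$ at $z$. Nakayama's lemma gives
$\G_T(\fa^c)=\G_T$ at $(z,0)$, that is, $c\,\gamma_{(z,0)}(\fa)<1$.
\end{proof}

\para{1.4}
For the rest of \S1, fix $y\in Y$, a very ample divisor $H$, and an integer
$e\ge1$ such that
\begin{equation}\label{eq:degree}
  H^d\cdot Z\ge e^d\qquad\text{for every subvariety $Z\ni y$ of dimension $d\ge1$.}
\end{equation}
Put $R_j=H^0(Y,jH)$. Choose a section of $H$ that is nonzero at $y$, and use it
to trivialize $H$ on the open set $Y^\circ$ where it does not vanish. Then
$\C=R_0\subset R_1\subset\cdots\subset\Ocal(Y^\circ)$. Fix $k\ge2$ and put
$h=\dim R_k$.

Let $v$ be a valuation such that $Z(v)$ meets $Y^\circ$. In (1.4) and (1.5) we
also allow the trivial valuation, for which $Z(v)=Y$ and $a(v)=0$. A basis
$s_1,\dots,s_h$ of $R_k$ is \emph{adapted to $v$} if each subspace
$\{s\in R_j\mid v(s)\ge\lambda\}$, $j\le k$, is spanned by a subset of it. Such
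bases exist, because any two filtrations of a vector space split
simultaneously. We put
\[
  \lambda_i=v(s_i),\qquad k_i=\min\{j\mid s_i\in R_j\}.
\]
Unless stated otherwise, the basis is numbered so that
$0=\lambda_1\le\dots\le\lambda_h$. These numbers depend only on $v$ and $k$.

\begin{Lemma}\label{lem:growth}
There is a constant $b\geq0$, depending only on $Y$ and $H$, such that for every
non-increasing function $w:[0,\infty)\to[0,\infty)$,
\[
  \sum_i w(\lambda_i)(k-k_i)\ \ge\ \frac{k-b}{n+1}\sum_i w(\lambda_i).
\]
\end{Lemma}

\begin{proof}
By linearity we may take $w$ to be the characteristic function of
$[0,\lambda]$. Let $m_j$ be the dimension of $R_j/\{v>\lambda\}$. The assertion
becomes $(n+1)\sum_{j<k}m_j\ge(k-b)m_k$.

The ring $\bigoplus R_j$ is a finite module over a polynomial ring
$\C[x_0,\dots,x_n]$ with $x_i\in R_1$. Let $b$ bound the degrees of its
generators. Then $(m_j)$ is the Hilbert function of a graded quotient of this
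module. Passing to an initial module, we reduce to a quotient of
$\C[x_0,\dots,x_n]$ by a monomial ideal, with grading shifted by at most $b$.
It is enough to treat the unshifted case with $b=0$.

Count the pairs $(x^u,i)$, with weight $u_i$, where $x^u$ is a monomial of
degree $j$ outside the ideal. If $u_i>0$, then $x^u/x_i$ is also outside the
ideal. This gives $jm_j\le(j+n)m_{j-1}$, or
$jm_j-(j-1)m_{j-1}\le(n+1)m_{j-1}$. Now sum over $1\le j\le k$.
\end{proof}

\para{1.5}
We next perturb a valuation in the directions tangent to $Z(v)$. As in
\cite{O}, the Brunn--Minkowski inequality gives an estimate that is uniform in
$Z(v)$. Put $l=n+e^n$ and $b'=el+1$.

\begin{Lemma}\label{lem:lattice}
Let $1\le d\le n$, and let $\Gamma_0\subset\dots\subset\Gamma_k$ and
$C_0,C_1,\dots$ be finite subsets of $\N^d$. Assume that
$\Gamma_i+C_j\subset\Gamma_{i+j}$ for $i+j\le k$, that $\{0,1\}^d\subset C_d$,
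and that $d!\,\#C_j\ge e^d(j-e^n)^d$ for $j\ge e^n$. Then
\[
  \sum_{\alpha\in\Gamma_k}|\alpha|\ \ge\
  d\Bigl(e\sum_{j<k}\#\Gamma_j-b'\,\#\Gamma_k\Bigr).
\]
\end{Lemma}

\begin{proof}
Put $\tau_j=(d!\,\#\Gamma_j)^{1/d}$ and $I=[0,1]^d$. Suppose that
$\Gamma_j\ne\emptyset$ and $k-j>l$. Since $I+I=\{0,1\}^d+I$, we have
\[
  (\Gamma_j+I)+(C_{k-j-d}+I)\subset\Gamma_k+I .
\]
The Brunn--Minkowski inequality gives $\tau_j\le\tau_k-e(k-j-l)$. Therefore
\[
  \sum_{j<k}\#\Gamma_j\le l\,\#\Gamma_k+\frac1{d!}\int_0^{\tau_k/e}(\tau_k-ex)^d\,dx
  =\Bigl(l+\frac{\tau_k}{e(d+1)}\Bigr)\#\Gamma_k .
\]
Among the subsets of $\mathbb R_{\ge0}^d$ of volume $\#\Gamma_k$, the simplex
$\{|x|\le\tau_k\}$ minimizes the integral of $|x|$. Hence
\[
  \sum_{\alpha\in\Gamma_k}\Bigl(|\alpha|+\frac d2\Bigr)
  =\int_{\Gamma_k+I}|x|\,dx\ \ge\ \frac{d\,\tau_k}{d+1}\,\#\Gamma_k .
\]
The lemma follows by combining the two inequalities.
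\end{proof}

\begin{Lemma}\label{lem:move}
Let $v$ be $\ord_E$ or the trivial valuation. Assume that $Z=Z(v)$ contains $y$
and has dimension $d\ge1$. For each $z$ in a dense subset of $Z\cap Y^\circ$,
there are a basis $(s_i)$ adapted to $v$, integers $o_i\ge0$, and valuations
$v_\epsilon$ for all small rational $\epsilon>0$, such that:
\begin{enumerate}
  \item[(a)] $Z(v_\epsilon)=\{z\}$ and $a(v_\epsilon)=a(v)+d\epsilon$;
  \item[(b)] $v_\epsilon(s_i)\ge\lambda_i+\epsilon o_i$ for all $i$;
  \item[(c)] $\sum_{\lambda_i=\lambda}o_i\ge
     d\sum_{\lambda_i=\lambda}\bigl(e(k-k_i)-b'\bigr)$ for every $\lambda$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Realize $E$ on a log resolution $X'$ of $B$ and $\ff$. Let $x$ be a general
point of $E$ and $z$ its image. Then $x$ lies on no component of $B'$ or $F$
other than $E$, $z$ is a smooth point of $Z\cap Y^\circ$, and $E\to Z$ is smooth
at $x$. Choose $t_1,\dots,t_d\in R_1$ which restrict to local coordinates of
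$Z$ centered at $z$. Complete their pull-backs to local coordinates $(u,t,t')$
of $X'$ at $x$, with $E=\{u=0\}$. If $v$ is trivial, take $E=X'$ and omit $u$.

Let $v_\epsilon$ be the monomial valuation with weight $1$ on $u$, weight
$\epsilon$ on each $t_j$, and weight $0$ on $t'$. It satisfies (a).

For $0\neq s\in R_j$, put $\lambda=v(s)$ and expand $(s/u^\lambda)|_E$ as a
power series in $(t,t')$. Let $t^\alpha t'^{\beta}$ be the monomial occurring
in it for which $(|\alpha|,\alpha,|\beta|,\beta)$ is lexicographically
smallest, and put $\nu(s)=(\lambda,\alpha,\beta)$. Then
$\nu(ss')=\nu(s)+\nu(s')$. By Gaussian elimination, the number of values of
$\nu$ on a subspace equals the dimension of that subspace.

For each value of $\nu$ on $R_k$, choose an element with that value which lies
in $R_j$ with $j$ as small as possible. These elements form a basis adapted to
$v$. If $\nu(s_i)=(\lambda_i,\alpha_i,\beta_i)$, put $o_i=|\alpha_i|$. Then (b)
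holds as soon as $\epsilon o_i\le1$ for all $i$.

For (c), fix $\lambda$ and $\beta$, and put
\[
  \Gamma_j=\{\alpha\mid(\lambda,\alpha,\beta)\in\nu(R_j)\},\qquad
  C_j=\{\alpha\mid(0,\alpha,0)\in\nu(R_j)\}.
\]
Clearly $\Gamma_i+C_j\subset\Gamma_{i+j}$, and products of the $t_j$ show that
$\{0,1\}^d\subset C_d$. If $s|_Z\ne0$, then $s|_E$ is a power series in $t$
alone. Hence $\#C_j$ is the dimension of the restriction of $R_j$ to $Z$.

General sections $x_0,\dots,x_d$ of $H$ define a finite map $Z\to\PP^d$, whose
degree is at least $e^d$ by \eqref{eq:degree}. For a further general section
$x_{d+1}$, the function $x_{d+1}/x_0$ generates the corresponding field
extension. So the powers $x_{d+1}^i$ with $i<e^d$ are independent on $Z$ over
$\C[x_0,\dots,x_d]$. For $j\ge e^n$ this gives
\[
  \#C_j\ge\sum_{0\le i<e^d}\binom{j-i+d}{d}\ge\frac{e^d(j-e^n)^d}{d!}.
\]
Thus Lemma \ref{lem:lattice} applies. Finally, $\sum_{j<k}\#\Gamma_j$ is the
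sum of $k-k_i$ over the indices with $(\lambda_i,\beta_i)=(\lambda,\beta)$.
Summing over $\beta$ gives (c).
\end{proof}

\para{1.6}
Put $\eta=1/(hk)$. Let $\varphi$ be the convex function which equals $x^2$ at
the integer multiples of $\eta$ and is linear between them. For
$1/h\le\rho\le1$, let
\[
  \Pi_\rho=\Bigl\{p\in\mathbb R_{\ge0}^h \Bigm| \sum p_i=1,\
  \sum\varphi(p_i)\le\rho\Bigr\}.
\]
This is a convex polytope, invariant under permutations of the coordinates, and
it is rational when $\rho$ is. As $\rho$ increases from $1/h$ to $1$, it grows
continuously from the single point $(1/h,\dots,1/h)$ to the whole simplex.

\begin{definition}
For $z\in Y^\circ$, put
\[
  S_\rho(v)=\min_{p\in\Pi_\rho}\sum p_i\lambda_i,\qquad
  \sigma_\rho(z)=\sup\{\,S_\rho(v)/a(v)\mid z\in Z(v)\,\}.
\]
\end{definition}

If $(s_i')$ is any basis of $R_k$, numbered so that the $v(s_i')$ increase,
then $v(s_i')\le\lambda_i$. Since $\Pi_\rho$ is symmetric, for any numbering we
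have
\begin{equation}\label{eq:anybasis}
  S_\rho(v)\ge\min_{p\in\Pi_\rho}\sum p_i\,v(s_i').
\end{equation}

\begin{Lemma}\label{lem:sigma} { \ }
\begin{enumerate}
  \item[(a)] If $\rho$ is rational, the supremum defining $\sigma_\rho(z)$ is
    attained and is rational. The function $\sigma_\rho$ takes finitely many
    values on $Y^\circ$ and is upper semicontinuous.
  \item[(b)] $\sigma_\rho(y)$ is continuous in $\rho$, and $\sigma_1(y)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $\ell$ be a common denominator for the vertices of $\Pi_\rho$. For a
complete flag $U:R_k=U_1\supset\dots\supset U_h\ne0$, let
$\mathfrak b_i\subset\Ocal_Y$ be the base ideal of $U_i$. Put
\[
  \fa_U=\sum_{p\text{ a vertex of }\Pi_\rho}\ \prod_i\mathfrak b_i^{\,\ell p_i}.
\]
We have $v(\mathfrak b_i)\le\lambda_i$, with equality for all $i$ when
$U_i=\langle s_i,\dots,s_h\rangle$. Hence $\ell S_\rho(v)=\max_Uv(\fa_U)$ and
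$\ell\sigma_\rho(z)=\sup_U\gamma_z(\fa_U)$. The assertions follow from Lemma
\ref{lem:usc}, because the flag variety is projective.

(b) The ratios $\lambda_i/a(v)$ are at most $h\sigma_{1/h}(y)$, which is finite
by (a). So $S_\rho(v)/a(v)$ is continuous in $\rho$, uniformly in $v$. Also
$S_1(v)=\lambda_1=0$.
\end{proof}

\begin{Lemma}\label{lem:weights} { \ }
\begin{enumerate}
  \item[(a)] $S_\rho(v)$ is attained at a point of the form $p_i=w(\lambda_i)$,
    with $w\ge0$ non-increasing.
  \item[(b)] If $S_\rho(v)>0$ and it is attained at $p$, then
    $p_i\ge p_j-\eta$ whenever $\lambda_i\le\lambda_j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Rearrange a minimizer in non-increasing order, and then average it over
each set of indices on which $\lambda_i$ is constant.

(b) Otherwise $\varphi$ has a corner strictly between $p_i$ and $p_j$. Moving a
little mass from $p_j$ to $p_i$ then lowers $\sum\varphi(p_i)$ and does not
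raise $\sum p_i\lambda_i$. From the new point we can move slightly towards
$(1,0,\dots,0)$ without leaving $\Pi_\rho$. Since $\lambda_1=0$, this gives a
value smaller than $S_\rho(v)$, a contradiction.
\end{proof}

\para{1.7}
The following proposition is the aim of this section.

\begin{Proposition}\label{prop:point}
Put $\theta=\bigl(1-\frac1k\bigr)\bigl(e\,\frac{k-b}{n+1}-b'\bigr)$, and assume
that $\theta>0$.
\begin{enumerate}
  \item[(a)] $\sigma_{1/h}(y)\ge\theta$.
  \item[(b)] If $\rho$ is rational and $0<\sigma_\rho(y)<\theta$, then every
    valuation $v$ attaining $\sigma_\rho(y)$ has $Z(v)=\{y\}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
In case (a), let $v$ be trivial and $\rho=1/h$. In case (b), suppose that
$v=\ord_E$ attains $\sigma_\rho(y)$ and that $\dim Z(v)\ge1$. In both cases put
$d=\dim Z(v)$, and take $z$, $s_i$, $o_i$ and $v_\epsilon$ from Lemma
\ref{lem:move}.

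For small $\epsilon$, the minimum of $\sum p_i(\lambda_i+\epsilon o_i)$ on
$\Pi_\rho$ is attained at a vertex $p$ which also minimizes
$\sum p_i\lambda_i$. By \eqref{eq:anybasis},
\[
  S_\rho(v_\epsilon)\ge S_\rho(v)+\epsilon\sum p_io_i .
\]
The function $w(\lambda)=\min\{p_i\mid\lambda_i\le\lambda\}$ is non-increasing,
and $p_i-\eta\le w(\lambda_i)\le p_i$. This is clear in case (a), and follows
from Lemma \ref{lem:weights}(b) in case (b). In particular
$\sum w(\lambda_i)\ge1-1/k$. By Lemmas \ref{lem:move}(c) and \ref{lem:growth},
\[
  \sum p_io_i\ \ge\ \sum w(\lambda_i)o_i\ \ge\
  d\sum w(\lambda_i)\bigl(e(k-k_i)-b'\bigr)\ \ge\ d\theta .
\]
So for each $z$ in a dense subset of $Z(v)\cap Y^\circ$ there is an
$\epsilon>0$ with
\[
  \sigma_\rho(z)\ \ge\ \frac{S_\rho(v)+d\epsilon\theta}{a(v)+d\epsilon}.
\]
In case (a) the right side is $\theta$, and we conclude by semicontinuity. In
case (b) it is greater than $\sigma_\rho(y)$. By Lemma \ref{lem:sigma}(a), the
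set $\{z\mid\sigma_\rho(z)>\sigma_\rho(y)\}$ is closed in $Y^\circ$. It
therefore contains $y$, which is absurd.
\end{proof}

\section{A theorem of Fujita type without the Cartier hypothesis}

\para{2.1}
Let $L$ be an ample line bundle on $Y$. For smooth $Y$, Fujita \cite{F}
conjectured that $K_Y+mL$ is free for $m\ge n+1$ and very ample for $m\ge n+2$.
Freeness was proved for threefolds in \cite{EL}, with a quadratic bound in
\cite{AS}, and with a linear bound in \cite{H}. The conjectured bound was
obtained recently.

\vspace{4pt}
{\bf Theorem. (\cite{O})}
{\em If $Y$ is smooth, then $K_Y+mL$ is globally generated for every
$m\ge n+1$.}
\vspace{4pt}

On singular varieties there are criteria for normal surfaces in terms of
Kawachi's invariant \cite{M}, for terminal threefolds \cite{ELM}, and for klt
pairs with a quadratic bound \cite{Ko2}. These concern points where the adjoint
divisor is Cartier.

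For direct images over a smooth base, Popa and Schnell \cite{PS} conjectured in
particular that $f_*\omega_X\otimes L^{n+1}$ is globally generated. If $L$ is
itself free, this follows from (1.2) by Castelnuovo--Mumford regularity.
Kawamata \cite{Ka} proved it when $n\le4$ and $f$ is smooth outside a normal
crossing divisor. For arbitrary $f$ and $L$, generation at general points or at
regular values was proved with quadratic bounds in \cite{DM} and \cite{I}.

Our proof does not use the theorem of \cite{O}, but it takes several ideas from
that paper: optimizing over bases in one fixed degree, passing to the flag
variety, and excluding positive-dimensional centers by a tangential variation.
Moving to a general point of a center goes back to \cite{AS}. The device of
adapting a basis to a second filtration, here $(R_j)$, is that of Abban and
Zhuang \cite{AZ}. What we add is the discrepancy $a(v)$ with Lemma
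\ref{lem:usc}, the truncated polytope of (2.4), and the use of symmetric
products in (2.7).

\para{2.2}
Let $Y$ be a projective variety of dimension $n\ge1$, and let $y\in Y$. We
prove the following statements.

\begin{Theorem}\label{thm:main}
Let $N$ be a nef and big $\Q$-Cartier $\Q$-divisor on $Y$ such that
\begin{equation}\label{eq:hyp}
  N^d\cdot Z>n^d\qquad\text{for every subvariety $Z\ni y$ of dimension $d\ge1$.}
\end{equation}
Let $\G$ be an adjoint sheaf for $N$. Then $\G$ has a global section $s$ with
$s\notin\m_y\G_y$. More precisely, there is a valuation $v$ with $Z(v)=\{y\}$
such that $v(s)\le v(g)$ for all $g\in\G_y$.
\end{Theorem}

If $\G$ is invertible at $y$, this is freeness at $y$. In general it says that
$s$ belongs to a minimal system of generators of $\G_y$.

\begin{Corollary}\label{cor:cases}
Each of the following sheaves has a global section which is a minimal generator
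at $y$.
\begin{enumerate}
  \item[(a)] $f_*\omega_X\otimes L^m$ for $L$ ample and $m\ge n+1$, where
    $f:X\to Y$ is any surjection from a smooth projective variety with
    $f_*\omega_X\ne0$. This includes $\omega_Y\otimes L^m$ when $Y$ has
    rational singularities.
  \item[(b)] $\Ocal_Y(M)$, where $(Y,\Delta)$ is klt, $M$ is a $\Q$-Cartier
    integral Weil divisor, and $N=M-(K_Y+\Delta)$ is nef and big and satisfies
    \eqref{eq:hyp}.
\end{enumerate}
\end{Corollary}

The non-Cartier case has consequences for line bundles as well.

\begin{Theorem}\label{thm:jets}
Let $(Y,\Delta)$ be klt of dimension $n\ge2$, $L$ an ample Cartier divisor, $M$
a $\Q$-Cartier integral Weil divisor, and $r\ge1$ an integer. Assume that
$M-(K_Y+\Delta)-tL$ is nef for some rational $t>rn$. Then for every $y\in Y$
the map
\[
  H^0(Y,\Ocal_Y(M))\longrightarrow\Ocal_Y(M)_y/\m_y^r\Ocal_Y(M)_y
\]
has rank at least $r$.
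\end{Theorem}

Suppose that $M$ is Cartier and $t>2n$. Taking $r=1$ and $r=2$, we see that
$|M|$ defines a morphism whose differential is nonzero on every Zariski tangent
space of $Y$. In particular, if $Y$ is smooth and $m\ge2n+1$, then every point
of $Y$ is a smooth point of some member of $|K_Y+mL|$.

\para{2.3}
We begin the proof of Theorem \ref{thm:main} by fixing the constants.

The numbers $N^d\cdot Z$ have bounded denominators. So there is a rational
$t>n$ with $N^d\cdot Z\ge t^d$ for all $Z\ni y$. Write $N\equiv D_1+D_2$, with
$D_1$ ample and $D_2$ effective and $\Q$-Cartier. For small rational
$\epsilon>0$, replace $N$ by $(1-\epsilon)N+\epsilon D_1$, $B$ by
$B+\epsilon f^*D_2$, and $t$ by $(1-\epsilon)t$. This does not change $\G$, so
we may assume that $N$ is ample.

Choose a positive integer $q$ such that $H=qN$ is very ample and $e=qt$ is an
integer. Then \eqref{eq:degree} holds, and \S1 applies. Put
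\[
  \kappa=k-\frac{k-b}{n+1}.
\]
As $k\to\infty$, the ratio $\theta/\kappa$ tends to $e/n>q$. Fix $k$ with
$\theta>q\kappa$. By Lemma \ref{lem:sigma}(b) and Proposition
\ref{prop:point}(a), we can choose a rational $\rho$ such that
$\sigma=\sigma_\rho(y)$ satisfies
\begin{equation}\label{eq:range}
  q\kappa<\sigma<\theta .
\end{equation}
Let $v$ be a valuation attaining $\sigma$.

\para{2.4}
The ideals $\fa_U$ of Lemma \ref{lem:sigma} come from sections of $\ell kH$,
and would only give the theorem for $t>n+1$. The next lemma replaces $k$ by
$\kappa$.

\begin{Lemma}\label{lem:ideal}
There are a positive integer $\ell$ with $\ell\kappa\in\N$ and a nonzero ideal
$\fc\subset\Ocal_Y$ such that $\fc\otimes\Ocal_Y(\ell\kappa H)$ is globally
generated and
\[
  v'(\fc)\le\ell S_\rho(v')\qquad\text{for all $v'$ with $y\in Z(v')$,}
\]
with equality for $v'=v$.
\end{Lemma}

\begin{proof}
Let $(s_i)$ be a basis adapted to $v$, with degrees $k_i$ as in (1.4).
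Consider the rational polytope
\[
  \Pi'=\Bigl\{p\in\Pi_\rho\Bigm|\sum p_ik_i\le\kappa\Bigr\}.
\]
It is nonempty by Lemmas \ref{lem:weights}(a) and \ref{lem:growth}. Let $\ell$
be a common denominator for $\kappa$ and the vertices of $\Pi'$. For each
vertex $p$, the product $\prod s_i^{\ell p_i}$ lies in $R_{\ell\kappa}$. Let
$\fc$ be the base ideal of the subspace of $R_{\ell\kappa}$ spanned by these
products. Then
\[
  v'(\fc)=\ell\min_{p\in\Pi'}\sum p_i\,v'(s_i).
\]
Since $\Pi'\subset\Pi_\rho$, we have $v(\fc)\ge\ell S_\rho(v)$.

Now let $(s_i')$ be a basis adapted to $v'$, with degrees $k_i'$. Fix $j$ and
$\lambda$, and consider the image of $\{s\in R_j\mid v'(s)\ge\lambda\}$ in
$R_j/R_{j-1}$. The $s_i'$ with $k_i'=j$ and $v'(s_i')\ge\lambda$ form a basis
of this image. The $s_i$ with $k_i=j$ and $v'(s_i)\ge\lambda$ are independent
in it. We can therefore renumber the $s_i'$ so that
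\[
  k_i'=k_i\quad\text{and}\quad v'(s_i)\le v'(s_i')\qquad\text{for all }i.
\]
By Lemma \ref{lem:weights}(a), $S_\rho(v')=\sum p_iv'(s_i')$ for some
$p\in\Pi_\rho$ of the form $p_i=w(v'(s_i'))$, with $w$ non-increasing. Lemma
\ref{lem:growth}, applied to $v'$, gives $\sum p_ik_i\le\kappa$. Thus
$p\in\Pi'$, and $v'(\fc)\le\ell\sum p_iv'(s_i)\le\ell S_\rho(v')$.
\end{proof}

\para{2.5} {\bf Proof of Theorem \ref{thm:main}}

\vspace{3pt}

Put $c=1/(\ell\sigma)$. For every $v'$ with $y\in Z(v')$, Lemma
\ref{lem:ideal} gives
\[
  c\,v'(\fc)\le S_\rho(v')/\sigma\le a(v'),
\]
and both are equalities for $v'=v$. If $c\,v'(\fc)=a(v')$, then $v'$ attains
$\sigma$, so $Z(v')=\{y\}$ by \eqref{eq:range} and Proposition
\ref{prop:point}(b). In particular $Z(v)=\{y\}$.

Take a log resolution $\mu:X'\to X$ as in (1.1), with
$\fc\Ocal_{X'}=\Ocal(-G)$, and put $f'=f\mu$. By \eqref{eq:jump}, the support
of $\G/\G(\fc^c)$ is the union of the sets $f'(E)$, where $E$ runs over the
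components of $G$ with $c\ord_E(\fc)\ge a(\ord_E)$. Hence $y$ is an isolated
point of this support.

Next, we have
\[
  \mu^*P-\lfloor B'+cG\rfloor\equiv K_{X'}+\{B'+cG\}
  +c\bigl(\ell\kappa f'^*H-G\bigr)+\Bigl(1-\frac{q\kappa}{\sigma}\Bigr)f'^*N .
\]
The divisor $\ell\kappa f'^*H-G$ is base point free, and
$(1-q\kappa/\sigma)N$ is ample by \eqref{eq:range}. So $H^1(Y,\G(\fc^c))=0$ by
(1.2). It follows that $H^0(Y,\G)\to\G_y/\G(\fc^c)_y$ is surjective.

Choose $g\in\G_y$ with $v(g)=v(\ff)$, and a global section $s$ with
$s-g\in\G(\fc^c)_y$. By \eqref{eq:member},
\[
  v(s-g)>c\,v(\fc)-A_{X,B}(v)=v(\ff).
\]
Hence $v(s)=v(\ff)$, which is the least value of $v$ on $\G_y$. Since
$v(\m_y)>0$, the section $s$ does not lie in $\m_y\G_y$. \qed

\para{2.6} {\bf Proof of Corollary \ref{cor:cases}}

\vspace{3pt}

For (a), take $B=0$ and $N=mL$. If $Y$ has rational singularities, then
$\omega_Y=f_*\omega_X$ for any resolution $f$.

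For (b), let $f:X\to Y$ be a log resolution of $\Delta$ and $M$, and write
$K_X+\Delta_X=f^*(K_Y+\Delta)$. Put
\[
  P=\lceil f^*M-\Delta_X\rceil,\qquad B=P-(f^*M-\Delta_X).
\]
Then $(X,B)$ is klt and $P=K_X+B+f^*N$. Since $f_*P=\lceil M-\Delta\rceil=M$,
we have $f_*\Ocal_X(P)\subset\Ocal_Y(M)$. Conversely, let $\psi$ be a rational
function with $\dv\psi+M\ge0$ on an open set. Over this set
$\dv\psi+f^*M\ge0$, and so $\dv\psi+P\ge-\Delta_X$. The left side is integral,
and the coefficients of $\Delta_X$ are less than $1$. Thus $\dv\psi+P\ge0$.
Therefore $\Ocal_Y(M)=f_*\Ocal_X(P)$ is an adjoint sheaf for $N$. \qed

\para{2.7} {\bf Proof of Theorem \ref{thm:jets}}

\vspace{3pt}

Let $\pi:Y^r\to W$ be the quotient by the symmetric group, and let
$\mathrm{pr}_i:Y^r\to Y$ be the projections. Since $n\ge2$, $\pi$ is \'etale in
codimension one. Define $\Delta_W$ by
$\pi^*\Delta_W=\sum\mathrm{pr}_i^*\Delta$. A product of klt pairs is klt, so
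$(W,\Delta_W)$ is klt by \cite[Proposition 5.20]{KM}. Stabilizers act trivially
on the fibres of $L^{\boxtimes r}$, so this bundle descends to an ample line
bundle $L_W$ on $W$.

The sheaf $\mathcal M=\Ocal_Y(M)^{\boxtimes r}$ is reflexive of rank one. Let
$\G$ be the direct summand of $\pi_*\mathcal M$ on which the symmetric group
acts by the sign character. It is reflexive of rank one as well. Thus
$\G=\Ocal_W(M_W)$ for a Weil divisor $M_W$ with
$\pi^*M_W\sim\sum\mathrm{pr}_i^*M$, and
\[
  H^0(W,\G)=\textstyle\bigwedge^r H^0(Y,\Ocal_Y(M)).
\]
The divisor $M_W$ is $\Q$-Cartier and $M_W-(K_W+\Delta_W)-tL_W$ is nef, because
both properties hold after pulling back by $\pi$. Since $t>rn=\dim W$,
Corollary \ref{cor:cases}(b) applies at the point $\bar y=\pi(y,\dots,y)$. So
some global section of $\G$ lies outside $\m_{\bar y}\G_{\bar y}$.

If $g\in\m_y$, then $\mathrm{pr}_i^*g$ is a root of
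$\prod_j(T-\mathrm{pr}_j^*g)$, whose non-leading coefficients lie in
$\m_{\bar y}$. Thus $\mathrm{pr}_i^*g^r\in\m_{\bar y}\Ocal_{Y^r}$. In
characteristic zero the powers $g^r$ generate $\m_y^r$, so
$\mathrm{pr}_i^*\m_y^r\subset\m_{\bar y}\Ocal_{Y^r}$ for all $i$.

Suppose that the map in the theorem has rank less than $r$. Then $H^0(W,\G)$ is
spanned by products $u_1\wedge\dots\wedge u_r$ with
$u_1\in\m_y^r\Ocal_Y(M)_y$. Each of these lies in
$\m_{\bar y}(\pi_*\mathcal M)_{\bar y}$. Since $\G$ is a direct summand, each
lies in $\m_{\bar y}\G_{\bar y}$. This is a contradiction. \qed

\para{2.8}
We end with an illustration, and with the limits of these results.

\vspace{4pt}
\noindent\emph{Remarks.}

\emph{1.} Let $Y$ be a terminal threefold whose singular points are all of type
$\frac12(1,1,1)$, and let $L$ be an ample line bundle. Every member of
$|K_Y+4L|$ passes through the singular points. At such a point, the minimal
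generators of $\omega_Y$ correspond to the odd functions on $\C^3$ with nonzero
linear part. By Corollary \ref{cor:cases} and Bertini's theorem, a general
member of $|K_Y+4L|$ has an ordinary double point at each singular point of $Y$
and is smooth elsewhere.

\emph{2.} The inequalities \eqref{eq:hyp} must be strict, and $n+1$ cannot be
lowered in Corollary \ref{cor:cases}(a). Indeed, $\omega_{\PP^n}(n)$ has no
sections.

\emph{3.} Theorem \ref{thm:main} cannot give more than one generator in
general. Let $f:\PP^1\to Y$ identify $j$ distinct points to a single point $y$,
and let $L$ have degree one. Then $f_*\omega_{\PP^1}\otimes L^m$ needs at least
$j$ generators at $y$, while its space of global sections has dimension $m-1$.
For $m=2$ the theorem applies, and there is just one section up to scalars. For
any given $m\ge2$, the sheaf fails to be generated at $y$ as soon as $j\ge m$.

\emph{4.} Suppose that $Y$ is smooth and $M$ is free. For $r=2$, the fibre of
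the sheaf $\G$ of (2.7) at $\bar y$ is isomorphic to $\m_y/\m_y^2$, and $\G$ is
globally generated at $\bar y$ exactly when $|M|$ separates all tangent vectors
at $y$. The tangent part of Fujita's very ampleness conjecture thus asks for
all $n$ generators when $M=K_Y+(n+2)L$. We obtain one of them, when
$M=K_Y+(2n+1)L$.

\end{document}
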